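# Mim-width has no parameterized approximation, and mim-width one is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergougnoux, Bonnet and Duron proved that it is NP-hard to distinguish graphs of linear mim-width at most 1211 from graphs of sim-width at least 1216. We replace 1211 by 2, and 1216 by any constant, or even by any power of $\log n$. Under the Exponential Time Hypothesis (ETH), the second bound can be $n^{\Omega(1/\log\log n)}$. Consequently, unless P = NP, mim-width and its variants have no XP $f(\mathrm{OPT})$-approximation for any function $f$. By a separate reduction, we prove that recognizing graphs of mim-width 1, or of linear mim-width 1, is NP-complete.

## 1. Introduction

Many hard problems can be solved in polynomial time on a graph given with a decomposition of bounded mim-width [11]. We study the problem of finding such a decomposition. We consider six parameters: mim-width, one-sided mim-width, sim-width, and their linear versions. Sim-width is the smallest of the six and linear mim-width is the largest.

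### Previous results

* Sæther and Vatshelle [10] proved that computing mim-width is W[1]-hard, and that it has no polynomial-time constant-factor approximation unless NP = ZPP.
* Bergougnoux, Bonnet and Duron [1] proved that it is NP-hard to distinguish linear mim-width at most 1211 from sim-width at least 1216.
* Dupré la Tour, Lafond and Ndiaye [3] proved that recognizing (linear) mim-width at most 2 is NP-complete. They proved the same for (linear) sim-width 1 and (linear) one-sided mim-width 1. The case of linear sim-width 1 goes back to [12].
* Bonnet [2] recently ruled out polynomial-time constant-factor approximations of mim-width and sim-width assuming only P ≠ NP.

These results do not exclude an algorithm that, on graphs of width $k$, finds a decomposition of width $f(k)$ in time $n^{g(k)}$. Its existence is asked in [1] and, for sim-width, in [6, Question 1]. The recognition of mim-width 1 and of linear mim-width 1 is left open in both [1] and [3]. We settle both questions.

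### New results

Call a vertex order *thin* if every cut between a prefix and the remaining vertices has sim-value at most 1 and mim-value at most 2. Call a graph *thin* if it has a thin order. A thin graph has linear sim-width at most 1 and linear mim-width at most 2.

**Theorem 1.** Consider the problem of distinguishing thin $n$-vertex graphs from $n$-vertex graphs of sim-width at least $k$.

* **(a)** It is NP-hard for every constant $k\ge2$.
* **(b)** It is NP-hard for $k=(\log n)^C$, for every constant $C>0$.
* **(c)** For $k=2^{(\log n)^{1-\varepsilon}}$ with any fixed $0<\varepsilon<1$, it has no polynomial-time algorithm unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.
* **(d)** There is $\delta>0$ such that, for $k=n^{\delta/\log\log n}$, it has no polynomial-time algorithm unless ETH fails.

**Theorem 2.** It is NP-hard to distinguish graphs of linear mim-width at most 1 from graphs of mim-width at least 2.

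**Corollary 3.** Let $w$ be any of the six parameters.

1. Unless P = NP, there are no functions $f,g$ such that $w(G)\le k$ can be distinguished from $w(G)>f(k)$ in time $g(k)\,n^{g(k)}$.
2. For every fixed $k\ge1$, deciding whether $w(G)\le k$ is NP-complete.

*Proof.* For the first item, run the algorithm with $k=2$ and apply Theorem 1(a). For the second, a decomposition can be checked in time $n^{O(k)}$. Hardness for $k\ge2$ follows from Theorem 1(a). For $k=1$, it follows from Theorem 2 for mim-width and linear mim-width, and from [3] for the other four parameters. ∎

### Methods

Theorem 1 starts from the min-max $s$–$t$ cut instances and the edge substitution of Kasperski and Zieliński [7]. We represent their scenarios implicitly, as the induced matchings of a cograph. This keeps the instances small as the gap grows.

The main step, Lemma 4, turns a question about one cut into a question about a whole decomposition without loss. As in [1, 3], unrelated vertices are made adjacent. The use of large girth to isolate constraints is in the spirit of Feder and Vardi [4]. Only Theorem 1(b) uses a PCP theorem.

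The proof of Theorem 2, in Section 5, is independent of Sections 3 and 4.

## 2. Preliminaries

Logarithms are binary. Let $A\subseteq V(G)$. A matching $a_1b_1,\dots,a_rb_r$ with all $a_i\in A$ and all $b_i\notin A$ is *semi-induced* if $a_ib_j\notin E(G)$ for $i\ne j$. It is *induced* if, in addition, $\{a_1,\dots,a_r\}$ and $\{b_1,\dots,b_r\}$ are independent sets. The *mim-value* $\mathrm{mim}_G(A)$ and the *sim-value* $\mathrm{sim}_G(A)$ are the maximum sizes of such matchings, respectively. Both are unchanged when $A$ is replaced by its complement.

We have $\mathrm{mim}_G(A)\le1$ if and only if the sets $N(a)\setminus A$, for $a\in A$, are nested.

A *layout* of $G$ is a tree with leaf set $V(G)$ whose internal nodes have degree 3. Each tree edge defines a cut of $G$. The mim-width (sim-width) of $G$ is the minimum, over all layouts, of the largest mim-value (sim-value) of such a cut. The linear versions use the prefix cuts of a vertex order instead. One-sided mim-width is defined in the same way from a cut function lying between sim and mim; we need nothing else about it.

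An *obstruction* for a cut is an induced matching of size 2, or a semi-induced matching of size 3, across that cut. Thus an order is thin exactly when no prefix cut has an obstruction. We will use the following observation.

> **(∗)** The vertices of an obstruction form a cycle of length 4 or 6 in the complement graph $\overline G$.

The cycles are $a_1a_2b_1b_2$ and $a_1b_2a_3b_1a_2b_3$.

We also use two standard facts.

* If at least two leaves of a layout are marked, some tree edge has at least a third of the marked leaves on each side.
* In the hypercube $Q_d$, at least $\min(|S|,2^d-|S|)$ edges leave any vertex set $S$ (see [5]).

## 3. From one cut to a whole layout

Let $X$ be a set with two distinct distinguished elements $s,t$. A *separation* of $X$ is a subset containing $s$ but not $t$.

A *labelled graph* $I=(H,X,\lambda)$ consists of a graph $H$ with at least two vertices, such a set $X$, and a map $\lambda:V(H)\to X$. Define
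$$\mathrm{val}(I)=\min\{\mathrm{sim}_H(\lambda^{-1}(S)) : S\text{ is a separation of }X\}.$$
Call $I$ *good* if, for some separation $S$, the set $\lambda^{-1}(S)$ is a prefix of a thin order of $H$.

**Lemma 4.** Given a labelled graph $I=(H,X,\lambda)$ and an integer $k\ge1$, one can construct, in time polynomial in $|V(H)|+|X|+k$, a graph $G$ such that:

* if $I$ is good, then $G$ is thin;
* if $\mathrm{val}(I)\ge k$, then $G$ has sim-width at least $k$.

*Proof.* Let $h=|V(H)|$. For a positive integer $d$, put
$$m=12khd,\qquad K=(2mdh)^6.$$
Choose the least $d$ with $2^d\ge 8mK$. Since $mK=O(k^7h^{13}d^{13})$, the number $2^d$ is polynomial in $k$ and $h$.

**Vertices and links.** Start with the vertices of $Q_d$, called *hubs*, in any fixed order. For each edge $f=uv$ of $Q_d$, with $u<v$, do the following.

* Add a copy $H_f$ of $H$. Write $a_f$ for the copy of $a\in V(H)$.
* Add a vertex $(x,f)$ for each $x\in X\setminus\{s,t\}$. Set $(s,f)=u$ and $(t,f)=v$.
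* For each $a\in V(H)$, join $a_f$ to $(\lambda(a),f)$ by a path with three edges and two new internal vertices. The edges of these paths are the *links of $f$*.

These are all the vertices of $G$. There are $3hd\,2^{d-1}$ links.

Consider the hypergraph on $V(G)$ whose hyperedges are the links and the sets $V(H_f)$. Its paths and cycles are those of its incidence graph, with length counted as the number of hyperedges used.

This hypergraph has no cycle of length at most 6. Indeed, the links form a forest of subdivided stars, so every cycle uses some $V(H_f)$. The sets $V(H_f)$ are pairwise disjoint, and any path of links between two distinct vertices of their union has six links. Hence every cycle has length at least 7.

**Batches.** While at least $mK$ links are unused, choose $m$ unused links such that

1. they belong to $m$ pairwise vertex-disjoint edges of $Q_d$;
2. endpoints of different chosen links are at distance at least 6 in the current hypergraph.

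Mark these links as used, and replace their $m$ hyperedges by their union. Call this union a *batch*.

The choice can be made greedily. At all times, each vertex lies in at most $dh$ hyperedges and each hyperedge has at most $2m$ vertices. Choosing one link therefore excludes at most
$$6dh+2(2mdh)^5\,dh\le K$$
links, including itself.

No cycle of length at most 6 is created. Such a cycle would use the new batch, so two distinct vertices of the batch would be joined by a path of at most five other hyperedges. If these vertices lie in different chosen links, this contradicts condition 2. If they lie in the same link, that link already closed a cycle of length at most 6.

At the end, fewer than $mK\le 2^d/8$ links are unused. The number of batches is at most
$$3hd\,2^{d-1}/m=2^d/(8k).$$

**The graph $G$.** Its edges are the links, the edges of the copies $H_f$, and all pairs of vertices that lie in no common hyperedge of the final hypergraph.

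There are no cycles of length 2, so two hyperedges share at most one vertex. Thus each $H_f$ is an induced subgraph of $G$, and each batch induces the matching formed by its $m$ links.

Every cycle of length at most 6 in $\overline G$ lies within one hyperedge. To see this, note that each edge of the cycle lies in a unique hyperedge. If these hyperedges are not all equal, divide the cycle into maximal runs of edges lying in the same hyperedge. The runs and their endpoints give a closed non-backtracking walk of length at most 12 in the incidence graph. This walk contains a hypergraph cycle of length at most 6, a contradiction.

By (∗), **every obstruction in $G$ lies within one hyperedge.**

**Completeness.** Suppose a separation $S$ and a thin order of $H$ witness that $I$ is good. Partition $V(G)$ into *clusters*, one per hub, as follows. For $f=uv$ with $u<v$ and $x\in X$, take $(x,f)$ together with all vertices on the link paths of $f$ that end there. Put them in the cluster of $u$ if $x\in S$, and in the cluster of $v$ otherwise.

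List the clusters in the order of their hubs. Inside each cluster, use any order that agrees with the given thin order on every copy $H_f$. This is possible because the copies are disjoint. Since $\lambda^{-1}(S)$ is a prefix, the resulting order restricts to the given thin order on all of $H_f$. So no prefix cut has an obstruction within a copy $H_f$.

Each link lies within one cluster. By condition 1, the links of a batch lie in different clusters. A prefix splits at most one cluster, so it cuts at most one link of each batch. Hence it has no obstruction within a batch. An unused link is too small to contain an obstruction. The order is therefore thin.

**Soundness.** Suppose $\mathrm{val}(I)\ge k$, and take any layout of $G$. It has a cut $A$ with at least $2^d/3$ hubs on each side. At least $2^d/3$ edges of $Q_d$ cross this cut.

Assume $\mathrm{sim}_G(A)<k$. Then each batch has fewer than $k$ crossing links, so the total number of crossing links is less than
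$$k\cdot\frac{2^d}{8k}+\frac{2^d}{8}<\frac{2^d}{3}.$$
Hence some crossing edge $f$ of $Q_d$ has no crossing link. After complementing $A$ if necessary, the set $S=\{x\in X:(x,f)\in A\}$ is a separation. Moreover, $a_f\in A$ exactly when $\lambda(a)\in S$. As $H_f$ is an induced subgraph,
$$\mathrm{sim}_G(A)\ge\mathrm{sim}_H(\lambda^{-1}(S))\ge k,$$
a contradiction. ∎

## 4. Amplifying the gap

An *$r$-system* is a loopless multigraph $D$ with distinct vertices $s,t$, together with a nonempty family of $r$-element edge sets called *bundles*. The system is

* *positive* if some separation of $V(D)$ cuts at most one edge of every bundle;
* *negative* if every separation of $V(D)$ cuts all edges of some bundle.

**Lemma 5.** Given an $r$-system of total size $\sigma$ and an integer $j\ge1$, one can construct in time $\sigma^{O(j)}$ a graph that is thin if the system is positive, and has sim-width at least $r^j$ if the system is negative.

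*Proof.* We construct labelled graphs $I_i$ that are good in the positive case and satisfy $\mathrm{val}(I_i)\ge r^i$ in the negative case. The result then follows by applying Lemma 4 to $I_j$ with $k=r^j$.

Let $I_0$ be a single edge whose ends are labelled $s$ and $t$. It is good and has value 1.

To build $I_{i+1}$, take a copy of $I_i$ for every pair $(\beta,e)$, where $\beta$ is a bundle and $e\in\beta$. Identify the two distinguished labels of this copy with the two ends of $e$, in either order. All other labels are private to the copy. Only labels are identified; the vertex sets of the copies remain disjoint. The new label set consists of $V(D)$ and the private labels, with distinguished elements $s,t\in V(D)$.

Let $H_\beta$ be the disjoint union of the $r$ copies belonging to $\beta$. The graph of $I_{i+1}$ is obtained by adding all edges between $H_\beta$ and $H_{\beta'}$ for all $\beta\ne\beta'$. The size of $I_j$ is $\sigma^{O(j)}$.

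*Negative case.* A separation $S$ of the new label set cuts all edges of some bundle $\beta$. On each of the $r$ copies in $H_\beta$, either $S$ or its complement restricts to a separation. By induction, each copy has an induced matching of size $r^i$ across the cut. There are no edges between these copies, so the union of the matchings is induced and has size $r^{i+1}$.

*Positive case.* Take a separation $S_D$ of $V(D)$ that cuts at most one edge per bundle. Take a separation $S_i$ and a thin order witnessing that $I_i$ is good. Extend $S_D$ to a separation $S$, and order each copy $(\beta,e)$, as follows.

* If $e$ is not cut, put all private labels on the side containing its ends, and use the given order.
* If $e$ is cut and the copy's label $s$ lies in $S_D$, use $S_i$ and the given order.
* Otherwise use the complement of $S_i$ and the reversed order, which is also thin.

Call a vertex *left* if its label is in $S$, and *right* otherwise. Order $H_\beta$ copy by copy: first the uncut copies on the left, then the copy whose edge is cut, if there is one, and then the uncut copies on the right. A prefix splits at most one copy, so this order is thin. Its left vertices form a prefix.

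Finally, list the left parts of all the $H_\beta$, followed by their right parts, preserving the order within each $H_\beta$. The graphs $H_\beta$ are completely joined to each other, so by (∗) every obstruction lies within one of them. The final order is therefore thin, and $I_{i+1}$ is good. ∎

The next two constructions turn unsatisfiable formulas into negative systems. If a construction produces no bundle, the formula is therefore satisfiable. We ignore this trivial case.

### Proof of Theorem 1(a), (c) and (d)

We use the following 2-system from [7]. Let $\varphi$ be a 3-CNF formula with $N\ge2$ distinct clauses. Take internally disjoint $s$–$t$ paths, one per clause, with one edge per literal of the clause. The bundles are the pairs of edges carrying complementary literals.

If $\varphi$ is satisfiable, cut each path at one true literal. This shows that the system is positive. Conversely, every separation cuts an edge of every path. If it cuts no complementary pair, the literals on its cut edges can all be made true, and they satisfy $\varphi$. Thus the system is negative when $\varphi$ is unsatisfiable.

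By Lemma 5, we obtain in time $N^{O(j)}$ a graph with $n\le N^{cj}$ vertices, for an absolute constant $c\ge1$. It is thin if $\varphi$ is satisfiable and has sim-width at least $2^j$ otherwise.

For (a), take $j=\lceil\log k\rceil$.

For (c), take $j=\lceil(\log N)^{1/\varepsilon}\rceil$. The reduction takes quasi-polynomial time. Since $\log n\le cj^{1+\varepsilon}$, we have $(\log n)^{1-\varepsilon}\le cj^{1-\varepsilon^2}\le j$ for large $N$.

For (d), take $j=\lceil N^{1/4}\rceil$. For large $N$,
$$\frac{\log n}{\log\log n}\le\frac{cj\log N}{\log(cj\log N)}\le4cj.$$
Thus $n^{\delta/\log\log n}\le2^j$ for $\delta=1/(4c)$. A formula with $v$ variables has $N=O(v^3)$. A polynomial-time distinguishing algorithm would therefore solve 3-SAT in time $2^{O(v^{3/4}\log v)}$, contradicting ETH. ∎

### Proof of Theorem 1(b)

A *projection game* consists of a bipartite multigraph $(U,V,E)$ without isolated vertices, alphabets $\Sigma_U,\Sigma_V$, and maps $\pi_e:\Sigma_U\to\Sigma_V$ for $e\in E$. Its *value* is the largest fraction of edges $e=uv$ with $\pi_e(a_u)=b_v$, over all assignments $a_u\in\Sigma_U$ and $b_v\in\Sigma_V$.

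We use the following case of the theorem of Moshkovitz and Raz [9].

> There is a constant $0<\gamma\le1$ and a polynomial-time reduction from 3-SAT instances of sufficiently large size $N$ to projection games with alphabets of size at most $2^{\sqrt{\log N}}$. Satisfiable instances give value 1. Unsatisfiable instances give value at most $\rho=(\log N)^{-\gamma}$.

Put $r=\lfloor\rho^{-1/2}\rfloor\le\sqrt{\log N}$. We build an $r$-system of polynomial size.

Call $b\in\Sigma_V$ *admissible* for $v$ if $\pi_e^{-1}(b)\ne\emptyset$ for every edge $e$ at $v$. If some $v$ has no admissible symbol, the formula is unsatisfiable, and we output $r$ parallel $s$–$t$ edges forming one bundle.

Otherwise, for each $v\in V$ create an $s$–$t$ path $P_v$ with one edge per admissible symbol. For each game edge $e$ at $v$ and each admissible $b$, add a path parallel to the edge $b$ of $P_v$. This path has one edge, named $(e,a)$, for each $a\in\pi_e^{-1}(b)$. All paths have new internal vertices.

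For each $u\in U$, choose a prime $p$ between $\max(r,\deg u)$ and twice that number. Choose a map $\psi$ from $\mathbb F_p$ to the game edges at $u$ whose fibres have size at most $2p/\deg u$. For $x,y\in\mathbb F_p$, put $e_i=\psi(x+iy)$ for $1\le i\le r$. Declare
$$\{(e_1,a_1),\dots,(e_r,a_r)\}$$
a bundle whenever these edges exist and $a_1,\dots,a_r$ are distinct. There are polynomially many bundles, because $|\Sigma_U|^r\le N$.

Suppose an assignment satisfies the whole game. Cut each $P_v$ at $b_v$. For each $e=uv$, cut the path parallel to $b_v$ at $(e,a_u)$, and leave all other parallel paths uncut. At most one edge of each bundle is cut, so the system is positive.

Now suppose the value is at most $\rho$, and take any separation. Choose a cut edge $b_v$ on each $P_v$. For each $e=uv$, choose a cut edge $(e,a_e)$ on the corresponding parallel path, so that $\pi_e(a_e)=b_v$. For some $u$, no symbol occurs as $a_e$ on more than a $\rho$ fraction of the edges at $u$. Otherwise the most frequent symbols, together with the $b_v$, would give value greater than $\rho$.

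For this $u$, choose $x,y$ uniformly at random. The edges $e_1,\dots,e_r$ are pairwise independent, so $\Pr[a_{e_i}=a_{e_{i'}}]\le2\rho$ for $i\ne i'$. Since $\binom r2\cdot2\rho<1$, some choice makes all the $a_{e_i}$ distinct. All edges of the corresponding bundle are cut. Hence the system is negative.

Apply Lemma 5 with a constant $j>2C/\gamma$. The resulting graph has $n=N^{O(1)}$ vertices, and $r^j\ge(\log n)^C$ for large $N$. ∎

## 5. Mim-width one

We now prove Theorem 2. The notation of this section is independent of the previous two.

The construction forces any layout of mim-width 1 to pass through a sequence of clause gadgets in a prescribed order. A variable vertex may be placed early (true) or late (false). An unsatisfied clause forces a cycle of precedence constraints in its gadget.

We will certify linear mim-width 1 as follows. Suppose that the vertices of $G$ are ordered and have real weights $(p(v),q(v))$ such that
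$$\text{for }u\text{ before }v,\qquad uv\in E(G)\iff p(u)+q(v)>0. \tag{R}$$
Then the neighbourhoods across any prefix cut are nested according to $p$. Hence $G$ has linear mim-width at most 1.

### 5.1 The formula

We reduce from 2-colourability of 3-uniform hypergraphs, which is NP-complete [8]. Regard the vertices $x_1,\dots,x_n$ as Boolean variables. For each hyperedge $\{x_i,x_j,x_k\}$, write the clauses $x_i\vee x_j\vee x_k$ and $\neg x_i\vee\neg x_j\vee\neg x_k$. List all positive clauses before all negative clauses.

Replace each clause $\ell_i\vee\ell_j\vee\ell_k$, where $i<j<k$, in place by the three consecutive clauses
$$\ell_i\vee U,\qquad \neg U\vee V\vee\ell_k,\qquad \ell_j\vee\neg V,$$
using two new variables $U,V$. The resulting formula $\Phi=C_1\wedge\dots\wedge C_T$ is satisfiable exactly when the hypergraph is 2-colourable. It has the following property.

**(F1)** For every variable, each positive occurrence is in an earlier clause than each negative occurrence.

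Partition the variables into *levels*. Each $x_i$ forms a level, and each pair $\{U,V\}$ forms a level. Number the levels $1,\dots,\Lambda$ so that $x_1,\dots,x_n$ appear in increasing order and each pair $\{U,V\}$ lies between the variables $x_j$ and $x_k$ of its clause.

An original variable on level $l$ gets weights $(p,q)=(4l,4l)$. For a pair on level $l$, give $U$ the weights $(4l+1,4l)$ and $V$ the weights $(4l,4l+1)$. Distinct variables have distinct $p$-weights and distinct $q$-weights.

Each clause $C_t$ uses exactly two levels, its *lower* and *upper* level. Let $a_t$ be the largest weight on its lower level and $b_t$ the smallest weight on its upper level. Then $a_t\ge4$ and $a_t+3\le b_t\le4\Lambda$. Inspection of the three clause types gives the following.

**(F2)** On each of its two levels, $C_t$ has at most one positive and at most one negative literal. On the lower level, a literal $\neg X$ has $p(X)=a_t$, and a literal $X$ has $q(X)=a_t$. On the upper level, a literal $\neg X$ has $p(X)=b_t$, and a literal $X$ has $q(X)=b_t$.

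### 5.2 The graph

Put
$$N=4\Lambda+4,\quad M=N+2,\quad \eta=\frac1{8T},\quad \delta_t=2(T+1-t)\eta,\quad \varepsilon_t=2t\eta.$$
Thus $\delta_t,\varepsilon_t\in[2\eta,1/4]$. The graph $G$ has a vertex for each variable, weighted as above, and the following further vertices.

**Clause blocks.** For $1\le t\le T$, let $B_t=\{y_t,y'_t,c_t,c'_t\}$. Both weights of $y_t$ are $-a_t$. Both weights of $y'_t$ are $-b_t+\eta$. The remaining weights are given by this table.

| Weight | Literal of $C_t$ | Value if present | Value if absent |
|---|---|---|---|
| $p(c_t)$ | negative, lower level | $a_t-\delta_t$ | $1$ |
| $q(c'_t)$ | positive, lower level | $a_t-\varepsilon_t$ | $1$ |
| $p(c'_t)$ | negative, upper level | $b_t+\delta_t$ | $N+1$ |
| $q(c_t)$ | positive, upper level | $b_t+\varepsilon_t$ | $N+1$ |

In every case,
$$p(c_t)<a_t<b_t<p(c'_t),\qquad q(c'_t)<a_t<b_t<q(c_t). \tag{1}$$

**End blocks.** Add four vertices with weights
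$$\alpha:(2,-M),\qquad\alpha':(N,-M),\qquad\beta:(-M,2),\qquad\beta':(-M,N).$$
These four vertices, the variables, and all $c_t,c'_t$ are called *rows*.

Let $W$ consist of 1 and all positive weights of rows. For each $w\in W$, add two vertices $L_w,R_w$, each with weights $(-w,-w)$. These vertices and all $y_t,y'_t$ are called *columns*.

Define two ordered blocks:
$$B_0=(\alpha,L_1,\alpha',L_2,\text{ the other }L_w),\qquad B_{T+1}=(\text{the other }R_w,\ R_2,\beta',R_1,\beta).$$

**Markers.** For $0\le t\le T$, add $z_t$ with weights $(0,M)$ and $z'_t$ with weights $(M,0)$.

**Edges.** Inside a clause block $B_t$, the edges are $y_tc_t$, $y_tc'_t$ and $c_tc'_t$. Adjacency of every pair not contained in one clause block is defined by (R), using the order
$$B_0,\ \text{variables},\ z_0,z'_0,\ B_1,\ z_1,z'_1,\ \dots,\ B_T,\ z_T,z'_T,\ B_{T+1}. \tag{2}$$

The construction takes polynomial time. The following properties follow directly from the weights.

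* **(G1)** The columns form an independent set. Among the columns, $z_t$ is adjacent exactly to those in $B_0,\dots,B_t$, and $z'_t$ exactly to those in $B_{t+1},\dots,B_{T+1}$. Also, $z_tz'_t\notin E(G)$.
* **(G2)** A row $u\notin B_{T+1}$ is adjacent to $R_w$ exactly when $p(u)>w$. A row $u\notin B_0$ is adjacent to $L_w$ exactly when $q(u)>w$.
* **(G3)** A variable is adjacent to $y_t$ exactly when its level is above the lower level of $C_t$. It is adjacent to $y'_t$ exactly when its level is at least the upper level of $C_t$. Rule (R) gives these answers whichever of the two vertices comes first.

### 5.3 Completeness

**Lemma 6.** If $\Phi$ is satisfiable, then $G$ has linear mim-width at most 1.

*Proof.* Fix a satisfying assignment. Start with order (2), and move the false variables to just before $B_{T+1}$. This changes no outcome of (R). Indeed, (G3) covers the pairs consisting of a variable and some $y_t$ or $y'_t$. In either order, (R) makes a variable adjacent to all other variables, all markers, and all $c_t,c'_t$.

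It remains to order each clause block. Fix $t$ and omit it from the names of the four vertices. Rule (R) is correct on $cc'$ and on $yy'$ in either order. By (1) and $a_t+3\le b_t$, it is correct on each of the other four pairs when that pair is ordered as follows:
$$y\prec c,\qquad c\prec y',\qquad y'\prec c',\qquad c'\prec y.$$

Choose a true literal of $C_t$, with variable $X$. Order the block and change one weight according to the next table.

| True literal | Order of $B_t$ | New weight |
|---|---|---|
| $\neg X$, lower level | $c,y',c',y$ | $q(y)=-p(c)+\eta$ |
| $X$, lower level | $y,c,y',c'$ | $p(y)=-q(c')+\eta$ |
| $\neg X$, upper level | $c',y,c,y'$ | $q(y')=-p(c')$ |
| $X$, upper level | $y',c',y,c$ | $p(y')=-q(c)$ |

Each order reverses exactly one of the four displayed relations, namely the one between its first and last vertex. The new weight makes (R) correct on that pair. We check that it changes the outcome on no other pair. All column weights remain negative, so pairs of columns are unaffected and the changes in different blocks do not interact.

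*Negative literal.* Only pairs consisting of the modified column and an earlier vertex $u$ can be affected. Such a pair is affected exactly when $p(u)$ lies in
$$(a_t-\delta_t-\eta,\ a_t]\quad\text{(lower level)},\qquad (b_t-\eta,\ b_t+\delta_t]\quad\text{(upper level)}.$$
By (F2), the only integer in the relevant interval is $p(X)$. No other vertex has this $p$-weight, and $X$ comes after $B_t$ because it is false.

Every positive non-integer $p$-weight in a block $B_s$ with $s<t$ is at distance at least $\delta_s\ge\delta_t+2\eta$ from every integer. It therefore lies outside the interval. Within $B_t$, by (1), only the intended row has its $p$-weight in the interval.

*Positive literal.* Only pairs consisting of the modified column and a later vertex $u$ can be affected. Such a pair is affected exactly when $q(u)$ lies in
$$(a_t-\varepsilon_t-\eta,\ a_t]\quad\text{(lower level)},\qquad (b_t-\eta,\ b_t+\varepsilon_t]\quad\text{(upper level)}.$$
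The only vertex with an integer $q$-weight in the relevant interval is $X$, which comes before $B_t$ because it is true. Positive non-integer $q$-weights in blocks $B_s$ with $s>t$ are at distance at least $\varepsilon_s\ge\varepsilon_t+2\eta$ from every integer. Within $B_t$, again only the intended row is affected.

Thus (R) holds for every pair in the final order with the final weights. ∎

### 5.4 Soundness

**Lemma 7.** If $G$ has mim-width at most 1, then $\Phi$ is satisfiable.

*Proof.* Fix a layout in which every cut has mim-value at most 1.

**Step 1: a chain of cuts.** For $0\le t\le T$, let $Z_t$ consist of $z_t$ and the columns of $B_0,\dots,B_t$. Let $Z'_t$ consist of $z'_t$ and the remaining columns. By (G1), these sets induce two stars with no edges between them.

No cut of the layout splits both stars, since it would then have an induced matching of size 2. So the minimal subtrees spanning $Z_t$ and $Z'_t$ are edge-disjoint. They are also vertex-disjoint: a common node would be internal, and each subtree would use at least two of its three edges. Hence some tree edge separates $Z_t$ from $Z'_t$. Let $A_t$ be the side containing $Z_t$.

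All these tree edges lie on the path $\Pi$ from $L_1$ to $R_1$, so the sets $A_t$ are nested. Since $y_t\in A_t\setminus A_{t-1}$, we have
$$A_0\subset A_1\subset\dots\subset A_T.$$

**Step 2: the end blocks.** The vertices $\alpha,\alpha'$ are non-adjacent, and both are adjacent to $z_0$ and $z'_0$. We have $z_0\in A_0$ and $z'_0\notin A_0$. If exactly one of $\alpha,\alpha'$ were in $A_0$, matching it to $z'_0$ and the other to $z_0$ would give a semi-induced matching of size 2. If neither were in $A_0$, then $L_1\alpha$ and $L_2\alpha'$ would form one. Therefore $B_0\subseteq A_0$.

The symmetric argument, using $z_T,z'_T$ and the edges $\beta R_1,\beta'R_2$, shows that $B_{T+1}\cap A_T=\emptyset$.

Now let $A$ be any cut of the layout with $A_0\subseteq A\subseteq A_T$. It has the following two properties.

* **(M1)** If rows $u,u'\in A$ satisfy $p(u)<p(u')$, then every neighbour of $u$ outside $A$ is adjacent to $u'$.
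* **(M2)** If rows $u,u'\notin A$ satisfy $q(u)<q(u')$, then every neighbour of $u$ in $A$ is adjacent to $u'$.

Indeed, the neighbourhoods across the cut are nested. By (G2), the vertex $R_{p(u)}$ in the first case, and $L_{q(u)}$ in the second, is adjacent to $u'$ but not to $u$. This determines the direction of the inclusion.

**Step 3: the clauses.** We claim that each $C_t$ contains a literal $X$ with $X\in A_t$, or a literal $\neg X$ with $X\notin A_{t-1}$.

Suppose this fails for some $t$, and omit the index $t$ from the vertices of $B_t$. Let $A$ be the side containing $L_1$ of an edge of $\Pi$, with $A_{t-1}\subseteq A\subseteq A_t$. Then $A$ contains all variables that occur negatively in $C_t$, and none that occurs positively.

Define four rows $g_1,\dots,g_4$ by the next table. Each is the variable of the indicated literal of $C_t$ if that literal is present, and the substitute otherwise. The listed properties follow from (F2), (G3), Step 2 and the weights.

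| Row | Literal | Substitute | Properties |
|---|---|---|---|
| $g_1$ | negative, lower | $\alpha$ | $g_1\in A,\quad p(c)<p(g_1),\quad g_1y\notin E(G)$ |
| $g_2$ | positive, lower | $\beta$ | $g_2\notin A,\quad q(c')<q(g_2),\quad g_2y\notin E(G)$ |
| $g_3$ | negative, upper | $\alpha'$ | $g_3\in A,\quad p(g_3)<p(c'),\quad g_3y'\in E(G)$ |
| $g_4$ | positive, upper | $\beta'$ | $g_4\notin A,\quad q(g_4)<q(c),\quad g_4y'\in E(G)$ |

Recall that $y$ is adjacent to both $c$ and $c'$, while $y'$ is adjacent to neither. Apply (M1) to $(c,g_1)$, (M2) to $(c',g_2)$, (M1) to $(g_3,c')$, and (M2) to $(g_4,c)$. These give, in turn, the four implications
$$c\in A\ \Longrightarrow\ y\in A\ \Longrightarrow\ c'\in A\ \Longrightarrow\ y'\in A\ \Longrightarrow\ c\in A.$$
Thus none of these cuts splits $B_t$.

In particular, $B_t$ lies outside $A_{t-1}$ and inside $A_t$. So two consecutive edges of $\Pi$ have sides
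$$A_{t-1}\subseteq A\subset A'\subseteq A_t\qquad\text{with}\qquad B_t\subseteq A'\setminus A.$$
The set $A'\setminus A$ is a side of the third tree edge at their common node. It contains $c$ and $c'$, but no $L_w$ or $R_w$. By (1) and (G2), the edges $cL_{q(c')}$ and $c'R_{p(c)}$ form a semi-induced matching of size 2 across this cut. This contradiction proves the claim.

**Step 4: the assignment.** Set $X$ to true exactly when $X\in A_s$ for some clause $C_s$ in which $X$ occurs positively.

If Step 3 gives a positive literal of $C_t$, that literal is true. Otherwise it gives a literal $\neg X$ with $X\notin A_{t-1}$. By (F1), every positive occurrence of $X$ is in a clause $C_s$ with $s<t$, and then $A_s\subseteq A_{t-1}$. Hence $X$ is false. Every clause is satisfied. ∎

Lemmas 6 and 7 prove Theorem 2.

## 6. Remaining questions

The bound of 1 on the linear sim-width in Theorem 1 is best possible, as is the threshold in Theorem 2. We do not know whether the two theorems can be combined, that is, whether it is NP-hard to distinguish linear mim-width 1 from mim-width at least $k$ for every constant $k$. We also do not know whether Theorem 1 holds with $k=n^{\varepsilon}$ for some $\varepsilon>0$.
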